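\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tn}{\tilde{\nabla}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\GCE}{\mathcal{GCE}}
\newcommand{\eps}{\epsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}\par\nopagebreak\noindent}

\title{The Landau equation as a Gradient Flow:\\ the full range of potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

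\begin{document}
\maketitle

\begin{abstract}
We prove that the H-solutions of the spatially homogeneous Landau equation are exactly the curves satisfying the Energy Dissipation Inequality for the Boltzmann entropy. This holds in every dimension $d\ge2$ and for every exponent $\gamma\in[-4,1]$, including the Coulomb case. Only bounded energy and finite initial entropy are assumed. In particular, every H-solution satisfies the entropy identity. For $\gamma\in(-4,0)$, we construct curves of maximal slope by a minimizing movement scheme for the unregularized entropy. In the three-dimensional Coulomb case, we show that every H-solution with sufficiently many moments is smooth for positive times, and is unique if its initial datum lies in a weighted $L^2$ space.
\end{abstract}

\section{Introduction}

The Landau equation describes the effect of grazing collisions on the velocity distribution of a plasma. For a spatially homogeneous density $f=f_t(v)$, with $v\in\R^d$, it takes the form
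\begin{equation}\label{eq:landau}
\partial_t f=\nabla\cdot\left(f\int_{\R^d}|v-v_*|^{2+\gamma}\,\Pi[v-v_*]\,(\nabla\log f-\nabla_*\log f_*)\,f_*\,dv_*\right).
\end{equation}
A star indicates evaluation or differentiation at $v_*$, and $\Pi[z]$ is the orthogonal projection onto $z^\perp$. In dimension three the exponents of interest fill the interval $[-4,1]$. They comprise the hard potentials $\gamma>0$, the Maxwellian case $\gamma=0$, and the soft potentials $\gamma<0$. The Coulomb interaction, for which the equation was derived, corresponds to $\gamma=-3$.

In terms of the nonlocal gradient
\[
\tn\phi=|v-v_*|^{1+\frac\gamma2}\,\Pi[v-v_*](\nabla\phi-\nabla_*\phi_*),
\]
the weak form of \eqref{eq:landau} and the dissipation of the entropy $\cH[f]=\int f\log f$ are
\[
\frac{d}{dt}\int\phi f=-\frac12\iint ff_*\,\tn\phi\cdot\tn\log f,\qquad D(f)=\frac12\iint ff_*|\tn\log f|^2 .
\]
Villani's H-solutions \cite{V98} are weak solutions for which $D$ is integrable in time. Following Erbar's work on the Boltzmann equation \cite{Erb}, Carrillo, Delgadino, Desvillettes and Wu \cite{CDDW} built a metric $d_L$ from $\tn$ and proposed to characterize H-solutions by the Energy Dissipation Inequality
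\begin{equation}\label{eq:EDI}
\cH[f_{t_1}]+\frac12\int_{t_0}^{t_1}|\dot f|^2(t)\,dt+\frac12\int_{t_0}^{t_1}D(f_t)\,dt\le\cH[f_{t_0}],
\end{equation}
where $|\dot f|$ is the speed of the curve for $d_L$. Their main result \cite[Theorem 12]{CDDW} establishes this for $d=3$ and $\gamma\in(-3,0]$ under the hypothesis
\begin{equation}\label{eq:A1}
(1+|v|)^{2-\gamma}f\in L^\infty\big(0,T;L^1\cap L^{\frac{3-\eta}{3+\gamma-\eta}}\big)\quad\text{for some }0<\eta\le3+\gamma .
\end{equation}
The Coulomb case is excluded, and \eqref{eq:A1} does not follow from the bounds that define an H-solution. They construct curves of maximal slope for a regularized entropy, and leave the corresponding question for $\cH$ open.

The closest later result is due to Duong and He \cite{DH}. They write $\tn$ as a cross product, observe that it then commutes with Gaussian mollification, and dispense with the $L^p$ bound. The price is that the weight $|v-v_*|^\gamma$ must be replaced by one comparable to $(1+|v-v_*|^2)^{\gamma/2}$. As they point out, their argument does not apply to the power laws in \eqref{eq:landau}.

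In this work we remove \eqref{eq:A1} for the true power laws, in the whole range $\gamma\in[-4,1]$ and in every dimension (Theorem~\ref{thm:equiv}). The main task is a chain rule for $\cH$ along curves of finite action, and the difficulty lies on the diagonal $v=v_*$. We use the lifting to $\R^{2d}$ of Guillen and Silvestre \cite{GS} and the commutation with Gaussians of \cite{Erb,DH}. The new ingredient is a cancellation. As a function of $v-v_*$, the field to be mollified is even and has zero mean on spheres, so its Gaussian average vanishes to second order on the diagonal. This can be quantified in $L^2(ff_*)$ with no information on $f$. It gains a factor $|v-v_*|^4$, which absorbs the singular weight as soon as $\gamma\ge-4$.

The chain rule has two further consequences. First, the scheme of Jordan, Kinderlehrer and Otto \cite{JKO} for $\cH$ and $d_L$ converges, up to subsequences, to a curve of maximal slope (Theorem~\ref{thm:JKO}). This answers the existence question of \cite{CDDW} for $\gamma\in(-4,0)$. The scheme has been used numerically in \cite{HW}.

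Second, the chain rule gives access to the regularity of arbitrary H-solutions in the Coulomb case. The monotonicity of the Fisher information \cite{GS} yields global smooth solutions, even for rough data \cite{Ji,DGGL}, but it does not say that a given H-solution is one of them. Golse, Gualdani, Imbert and Vasseur \cite{GGIV} bounded by $1/2$ the dimension of the set of singular times for solutions satisfying additional truncated entropy inequalities. Tabary \cite{Tab} proved weak--strong uniqueness under pointwise bounds on the logarithmic derivatives of the strong solution. We show that an H-solution with enough moments has no positive singular time (Theorem~\ref{thm:coulomb}).

The paper is organized as follows. Section~\ref{sec:prelim} fixes the definitions and states the results. Section~\ref{sec:metric} contains the properties of $d_L$ that we need. The chain rule and the equivalence are proved in Section~\ref{sec:EDE}, the minimizing movement scheme is treated in Section~\ref{sec:JKO}, and Section~\ref{sec:coulomb} deals with the Coulomb case.

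\section{Preliminaries and the main results}\label{sec:prelim}

\subsection{Notations and definitions}

Unless stated otherwise, $d\ge2$ and $\gamma\in[-4,1]$, and constants may depend on both. We write
\[
\gamma_+=\max(\gamma,0),\quad \jap v^2=1+|v|^2,\quad z=v-v_*,\quad \Omega=\{z\ne0\}\subset\R^{2d},\quad F=ff_* .
\]
We fix a cutoff $\chi\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$. For a probability measure $\mu$ we set $m_s(\mu)=\int\jap v^s d\mu$, and $\sP_{s,E}$ is the set of those with $m_s(\mu)\le E$. Measures are identified with their densities, and $\cH[\mu]=+\infty$ if $\mu$ has none. On $\sP_{2,E}$ the entropy is bounded below and weakly lower semicontinuous. Pinsker's inequality gives $\frac14\|f-g\|_1^2\le\cH[f]+\cH[g]-2\cH[\frac{f+g}2]$, and therefore
\begin{equation}\label{eq:strong}
f_n\rightharpoonup f\text{ in }\sP_{2,E}\quad\text{and}\quad\cH[f_n]\to\cH[f]<\infty\quad\Longrightarrow\quad f_n\to f\text{ in }L^1 .
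\end{equation}

We set $\tn\phi=0$ on the diagonal. Since $\gamma\ge-4$, treating $|z|\le1$ and $|z|\ge1$ separately gives
\begin{equation}\label{eq:basic}
|\tn\phi|\le C\big(\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty\big)\jap z^{1+\frac\gamma2}.
\end{equation}
Let $u\wedge u'=(u_iu'_j-u_ju'_i)_{i<j}$. For functions on $\R^{2d}$ we define
\[
L\Phi=z\wedge(\nabla-\nabla_*)\Phi,\qquad L\cdot\eta=\sum_{i<j}L_{ij}\eta_{ij}.
\]
Each $L_{ij}$ is a divergence-free vector field which annihilates functions of $|z|$ and $v+v_*$. If $\phi$ depends on one velocity, $L\phi$ stands for $L(\phi+\phi_*)$. With $\hat z=z/|z|$, the map $u\mapsto\hat z\wedge u$ is an isometry on $z^\perp$, and
\begin{equation}\label{eq:iso}
\hat z\wedge\tn\phi=|z|^{\gamma/2}L\phi .
\end{equation}

\begin{definition}[Dissipation]
Let $f$ be a probability density. Suppose that $LF=F\xi$ in the sense of distributions on $\Omega$, with $\xi\in L^2(|z|^\gamma F)$. We then define $\tn\log f\in z^\perp$ by $\hat z\wedge\tn\log f=|z|^{\gamma/2}\xi$, and
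\[
D(f)=\frac12\iint|z|^\gamma F|\xi|^2=\frac12\iint F|\tn\log f|^2 .
\]
For all other probability measures, $D=+\infty$.
\end{definition}

The definition makes sense because $LF$, and hence $\xi$, takes values in $z\wedge\R^d$. It agrees with the expression $2\iint|z|^\gamma|L\sqrt F|^2$ of \cite{V98}. By the Riesz representation theorem, every density satisfies
\begin{equation}\label{eq:dual}
2D(f)=\sup_{\eta\in C_c^\infty(\Omega)}\iint F\big(2L\cdot\eta-|z|^{-\gamma}|\eta|^2\big).
\end{equation}
In particular $D$ is weakly lower semicontinuous on densities.

\begin{definition}[Grazing continuity equation]
A pair $(\mu,U)$ belongs to $\GCE_T$ if $(\mu_t)_{t\in[0,T]}$ is a weakly continuous curve of probability measures with $\sup_tm_2(\mu_t)<\infty$, $U_t(v,v_*)\in\R^d$ is a Borel field, and
\begin{equation}\label{eq:GCE}
\int\phi\,d\mu_{t_1}-\int\phi\,d\mu_{t_0}=\frac12\int_{t_0}^{t_1}\!\!\iint\tn\phi\cdot U_t\,d\mu_t\,d\mu_t\,dt
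\end{equation}
for all $\phi\in C_c^\infty(\R^d)$ and $0\le t_0\le t_1\le T$, with an absolutely convergent integral. Its action at time $t$ is
\[
\cA_t=\cA(\mu_t,U_t)=\frac12\iint|U_t|^2\,d\mu_t\,d\mu_t .
\]
\end{definition}

\begin{definition}[H-solution]\label{def:H}
A curve of probability densities $(f_t)_{t\in[0,T]}$ is an H-solution if $\cH[f_0]<\infty$, $\int_0^TD(f_t)\,dt<\infty$, and $(f,-\tn\log f)\in\GCE_T$.
\end{definition}

We do not require conservation of energy, strong continuity in time, or any entropy inequality. These properties will be proved, so Definition~\ref{def:H} is equivalent to the one in \cite{CDDW}.

\subsection{Quick review of the metric framework}

Fix $E>0$. Our state space is
\[
\sX=\sP_{2,E}\quad\text{if }\gamma\le0,\qquad \sX=\sP_{s,E}\text{ for some }s>2+\gamma\quad\text{if }\gamma>0 .
\]
The Landau metric, which may take the value $+\infty$, is
\[
d_L^2(\lambda,\nu)=\inf\left\{\int_0^1\cA_t\,dt\ :\ (\mu,U)\in\GCE_1,\ \mu_t\in\sX,\ \mu_0=\lambda,\ \mu_1=\nu\right\}.
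\]
For $\gamma\le0$ this is the metric of \cite{CDDW}, whose grazing rates of finite action are the measures $U\,\mu\otimes\mu$. By reparametrization \cite[Theorem 5.4]{DNS}, $d_L$ is also the infimum of the lengths $\int\sqrt{\cA_t}\,dt$. Symmetry and the triangle inequality follow by reversing and concatenating curves.

We recall the terminology of \cite{AGS}, with the convention $0\cdot\infty=0$. A curve $\mu:[0,T]\to\sX$ is \emph{absolutely continuous} if $d_L(\mu_{t_0},\mu_{t_1})\le\int_{t_0}^{t_1}m$ for some $m\in L^2(0,T)$. Its \emph{metric derivative} $|\dot\mu|(t)=\lim_{h\to0}d_L(\mu_{t+h},\mu_t)/|h|$ then exists almost everywhere. We call $\sqrt D$ a \emph{strong upper gradient} of $\cH$ if, along every such curve,
\[
|\cH[\mu_{t_1}]-\cH[\mu_{t_0}]|\le\int_{t_0}^{t_1}\sqrt{D(\mu_t)}\,|\dot\mu|(t)\,dt
\]
whenever one of the two entropies is finite. A \emph{curve of maximal slope} is an absolutely continuous curve with $\cH[\mu_0]<\infty$ that satisfies \eqref{eq:EDI} for all $0\le t_0\le t_1\le T$. The \emph{local slope} is
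\[
|\partial\cH|(\mu)=\limsup_{d_L(\nu,\mu)\to0}\frac{(\cH[\mu]-\cH[\nu])^+}{d_L(\mu,\nu)} .
\]
The \emph{relaxed slope} $|\partial^-\cH|(\mu)$ is the infimum of $\liminf_n|\partial\cH|(\mu_n)$ over the sequences $\mu_n\rightharpoonup\mu$ with bounded entropy and bounded distance to $\mu$.

\subsection{Main results}

\begin{theorem}[Full equivalence]\label{thm:equiv}
Let $d\ge2$ and $\gamma\in[-4,1]$. Then $\sqrt D$ is a strong upper gradient of $\cH$ on $(\sX,d_L)$. Moreover, for a curve $(\mu_t)_{t\in[0,T]}$ of probability measures with bounded second moment and $\cH[\mu_0]<\infty$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item The curve has a density $f$ which is an H-solution.
\item There is $U$ such that $(\mu,U)\in\GCE_T$ and
\[
\cH[\mu_T]+\frac12\int_0^T\cA_t\,dt+\frac12\int_0^TD(\mu_t)\,dt\le\cH[\mu_0].
\]
\end{enumerate}
If $\mu$ takes values in $\sX$, which for $\gamma\le0$ is only a choice of $E$, they are also equivalent to
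\begin{enumerate}[label=(\roman*),start=3]
\item $\mu$ is a curve of maximal slope for $\cH$ with respect to $\sqrt D$.
\end{enumerate}
Every H-solution belongs to $C([0,T];L^1)$, conserves momentum and energy, and satisfies
\begin{equation}\label{eq:identity}
\cH[f_t]+\int_0^tD(f_r)\,dr=\cH[f_0]\qquad\text{for all }t\in[0,T].
\end{equation}
\end{theorem}

Given $\tau>0$, the minimizing movement scheme is
\begin{equation}\label{eq:JKO}
\nu^\tau_0=\mu_0,\qquad\nu^\tau_n\in\operatorname*{argmin}_{\lambda\in\sX}\Big[\cH[\lambda]+\frac1{2\tau}d_L^2(\nu^\tau_{n-1},\lambda)\Big],
\end{equation}
and we set $\mu_0^\tau=\mu_0$ and $\mu^\tau_t=\nu_n^\tau$ for $t\in((n-1)\tau,n\tau]$.

\begin{theorem}[Existence of curves of maximal slope]\label{thm:JKO}
Let $d\ge2$, $\gamma\in(-4,0)$, and $\mu_0\in\sP_{2,E}$ with $\cH[\mu_0]<\infty$. The minimizers in \eqref{eq:JKO} exist. Every sequence $\tau\to0$ has a subsequence along which $\mu^\tau_t\to f_t$ in $L^1$ for every $t\ge0$. On every interval $[0,T]$, the limit is a curve of maximal slope and an H-solution.
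\end{theorem}

\begin{theorem}[Regularity and uniqueness in the Coulomb case]\label{thm:coulomb}
Let $d=3$, $\gamma=-3$, and let $f_0$ be a probability density with $\cH[f_0]<\infty$ and $m_{92}(f_0)<\infty$. Then every H-solution starting from $f_0$ is smooth on $(0,T]\times\R^3$ and satisfies
\[
\int\frac{|\nabla f_t|^2}{f_t}\,dv\le C\Big(1+\frac1t\Big),\qquad0<t\le T .
\]
If in addition $\jap v^5f_0\in L^2$, there is exactly one H-solution starting from $f_0$, and the whole family $\mu^\tau$ converges to it.
\end{theorem}

\begin{remark}
The value $\gamma=-4$ is the last one for which $\tn\phi$ is locally bounded for every test function, so Theorem~\ref{thm:equiv} covers the whole range in which $d_L$ is defined in \cite{CDDW}. We make no claim for $\gamma<-4$. The endpoints are absent from Theorem~\ref{thm:JKO} because Lemma~\ref{lem:norm} needs an extra hypothesis there. In Theorem~\ref{thm:coulomb}, the number $92$ is inherited from \cite{CG}, and the proof relies on the smooth solutions of \cite{GS,Ji}. Uniqueness for data with only finite energy and entropy is not settled here.
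\end{remark}

\section{The Landau metric $d_L$}\label{sec:metric}

\subsection{Moments and conservation laws}

For hard potentials, the estimate \eqref{eq:basic} calls for a moment of order $2+\gamma$. The dissipation supplies it.

\begin{lemma}[Moment estimate]\label{lem:moment}
If $f\in\sP_{2,E}$, then $m_{2+\gamma_+}(f)\le C_E(1+D(f))$.
\end{lemma}

\begin{proof}
We may assume $\gamma\in(0,1]$ and $D(f)<\infty$. For $R\ge1$ and $n\ge R$, let
\[
\theta(v)=\chi(v/R)\,v,\qquad\varrho_n(v_*)=|v_*|^\gamma\big(1-\chi(v_*/4R)\big)\chi(v_*/n),\qquad\eta=\varrho_n(v_*)\,v_*\wedge\theta(v).
\]
On the support of $\eta$ we have $|v|\le2R$ and $|v_*|\ge4R$, so $|z|$ is comparable to $|v_*|$ and $\eta\in C_c^\infty(\Omega)$. Direct differentiation gives, uniformly in $n$,
\[
L\cdot\eta=-\varrho_n(v_*)\Big(|v_*|^2\,\nabla\cdot\theta-v_*\cdot(v_*\cdot\nabla)\theta\Big)+O\big(R|v_*|^{1+\gamma}\big).
\]
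We have $\int f\,\nabla\theta\,dv=\mathrm{Id}+O(E/R^2)$ and $d-1\ge1$. We can thus fix $R$, depending only on $E$, so that the average of the bracket against $f(v)$ is at least $\frac12|v_*|^2$. Set $S_n=\int f_*\varrho_n|v_*|^2dv_*$. Since $1+\gamma\le2$ and $|z|^{-\gamma}|\eta|^2\le C_E\,\varrho_n|v_*|^2$,
\[
\tfrac12S_n-C_E\le-\iint F\,L\cdot\eta=\iint F\,\xi\cdot\eta\le C_E\sqrt{D(f)\,S_n}.
\]
Hence $S_n\le C_E(1+D(f))$, and we let $n\to\infty$.
\end{proof}

\begin{lemma}[Conservation lemma]\label{lem:conserve}
Let $(\mu,U)\in\GCE_T$ satisfy $\int_0^T\big(\cA_t\,m_{2+\gamma_+}(\mu_t)\big)^{1/2}dt<\infty$. Then \eqref{eq:GCE} holds for every smooth $\phi$ with bounded first and second derivatives. Momentum and energy are conserved.
\end{lemma}

\begin{proof}
The functions $\chi(v/R)\phi$, $R\ge1$, have uniformly bounded first and second derivatives. The first claim follows from \eqref{eq:basic}, the Cauchy--Schwarz inequality and dominated convergence. Choosing $\phi=v_i$ gives the conservation of momentum.

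For the energy, take $\phi_R=R^2\Theta(|v|^2/R^2)$, where $\Theta\in C_c^\infty(\R)$ and $\Theta(r)=r$ on $[0,1]$. Then
\[
L\phi_R=2\Big(\Theta'(|v|^2/R^2)-\Theta'(|v_*|^2/R^2)\Big)\,v\wedge v_* ,
\]
which vanishes on $B_R\times B_R$. Also $|L\phi_R|\le C|z|^2$, because $\nabla^2\phi_R$ is uniformly bounded. Therefore $|\tn\phi_R|\le C(1+|z|^{\gamma_+/2}|v||v_*|)$. The squared norm of this majorant in $L^2(\mu_t\otimes\mu_t)$ is at most $Cm_2(\mu_t)\,m_{2+\gamma_+}(\mu_t)$, so we can let $R\to\infty$ in \eqref{eq:GCE}.
\end{proof}

\subsection{Properties of the metric}

The results of this subsection are close to those of \cite[Section 3]{CDDW} and \cite{DNS}. We give proofs by duality, which keep track of the endpoint exponents. For $\phi\in C_c^\infty(\R^d)$, let
\[
\|\phi\|_\nu^2=\frac12\iint|\tn\phi|^2\,d\nu\,d\nu .
\]
By \eqref{eq:basic}, $\|\phi\|_\nu\le C_\phi$ uniformly in $\nu\in\sX$. Every pair in $\GCE_T$ with values in $\sX$ satisfies
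\begin{equation}\label{eq:CS}
\Big|\int\phi\,d(\mu_{t_1}-\mu_{t_0})\Big|\le\int_{t_0}^{t_1}\|\phi\|_{\mu_t}\sqrt{\cA_t}\,dt .
\end{equation}
Hence $|\int\phi\,d(\lambda-\nu)|\le C_\phi\,d_L(\lambda,\nu)$. So $d_L$ separates points, and convergence for $d_L$ implies weak convergence.

Conversely, suppose that a weakly continuous curve in $\sX$ satisfies
\begin{equation}\label{eq:riesz}
\Big|\int_0^T\!\!\int\partial_t\phi\,d\mu_t\,dt\Big|\le\Lambda\Big(\int_0^T\|\phi_t\|_{\mu_t}^2\,dt\Big)^{1/2}
\end{equation}
for all finite sums $\phi$ of products of test functions on $(0,T)$ and on $\R^d$. The Riesz theorem then provides $U$ with $(\mu,U)\in\GCE_T$ and $\int_0^T\cA_t\,dt\le\Lambda^2$.

\begin{lemma}\label{lem:norm}
Let $\nu_n\rightharpoonup\nu$ in $\sX$. If $\gamma=-4$, assume that $\nu$ has no atoms. If $\gamma=0$, assume that $m_2(\nu_n)\to m_2(\nu)$. Then $\|\phi\|_{\nu_n}\to\|\phi\|_\nu$ for every $\phi\in C_c^\infty(\R^d)$.
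\end{lemma}

\begin{proof}
The function $|\tn\phi|^2$ is bounded by $C\jap z^{2+\gamma}$, which is uniformly integrable with respect to $\nu_n\otimes\nu_n$ in each case. It is continuous if $\gamma>-4$. If $\gamma=-4$, it is continuous off the diagonal, which is a null set for $\nu\otimes\nu$.
\end{proof}

\begin{proposition}[Metric derivative]\label{prop:speed}
Let $\mu:[0,T]\to\sX$.
\begin{enumerate}[label=(\alph*)]
\item If $(\mu,U)\in\GCE_T$ and $\int_0^T\cA_t\,dt<\infty$, then $\mu$ is absolutely continuous and $|\dot\mu|^2\le\cA_t$ almost everywhere.
\item Suppose that $\mu$ is absolutely continuous, and that $\mu_t$ has no atoms for almost every $t$ with $|\dot\mu|(t)>0$. Then there is $U$ with $(\mu,U)\in\GCE_T$ and $\cA_t=|\dot\mu|^2$ almost everywhere.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from $d_L(\mu_{t_0},\mu_{t_1})\le\int_{t_0}^{t_1}\sqrt{\cA_t}\,dt$.

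For (b), the map $t\mapsto\int\phi\,d\mu_t$ is absolutely continuous for every $\phi\in C_c^\infty$. We claim that
\begin{equation}\label{eq:speed}
\Big|\frac d{dt}\int\phi\,d\mu_t\Big|\le|\dot\mu|(t)\,\|\phi\|_{\mu_t}
\end{equation}
at every $t$ where both derivatives exist and either $|\dot\mu|(t)=0$ or $\mu_t$ has no atoms. The first case is immediate. In the second, join $\mu_t$ to $\mu_{t+h}$ by a curve $(\nu^h_r)_{r\in[0,1]}$ in $\sX$ of length at most $d_L(\mu_t,\mu_{t+h})+h^2$. By \eqref{eq:CS}, $\nu^h_{r_h}\rightharpoonup\mu_t$ as $h\to0$ for any choice of $r_h$. By Lemma~\ref{lem:conserve}, $m_2(\nu^h_r)=m_2(\mu_t)$. Lemma~\ref{lem:norm} gives $\sup_r\|\phi\|_{\nu_r^h}\to\|\phi\|_{\mu_t}$, and \eqref{eq:CS} applied to $\nu^h$ yields \eqref{eq:speed}.

Integration in time gives \eqref{eq:riesz} with $\Lambda^2=\int_0^T|\dot\mu|^2dt$. The resulting field satisfies $\int\cA_t\,dt\le\int|\dot\mu|^2dt$, and (a) forces equality almost everywhere.
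\end{proof}

\begin{proposition}[Lower semicontinuity]\label{prop:lsc}
If $\gamma\in(-4,0)$, then $d_L$ is weakly lower semicontinuous on $\sX\times\sX$, and each set $\{\nu\in\sX:d_L(\mu_0,\nu)<\infty\}$ is complete.
\end{proposition}

\begin{proof}
Let $\lambda_n\rightharpoonup\lambda$, $\nu_n\rightharpoonup\nu$ and $d_L(\lambda_n,\nu_n)\to\Lambda<\infty$. Choose connecting curves $\mu^n$ whose total actions tend to $\Lambda^2$. The set $\sX$ is weakly compact, and the curves are weakly equicontinuous by \eqref{eq:CS}. Along a subsequence, $\mu^n_t\rightharpoonup\mu_t$ for every $t$, and $\mu$ is a weakly continuous curve from $\lambda$ to $\nu$. Each $\mu^n$ satisfies \eqref{eq:riesz} with constant $\Lambda+o(1)$. By Lemma~\ref{lem:norm} and bounded convergence, $\mu$ satisfies it with constant $\Lambda$. Thus $d_L(\lambda,\nu)\le\Lambda$.

A Cauchy sequence has a weak cluster point, and converges to it by lower semicontinuity.
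\end{proof}

\section{Energy dissipation equality}\label{sec:EDE}

Theorem~\ref{thm:equiv} rests on the following statement.

\begin{proposition}[Chain rule]\label{prop:chain}
Let $\gamma\in[-4,1]$ and let $(\mu,U)\in\GCE_T$ satisfy
\begin{equation}\label{eq:hyp}
\int_0^T\sqrt{\cA_t}\,\Big(1+\sqrt{D(\mu_t)}\Big)\,dt<\infty .
\end{equation}
If $\cH[\mu_t]$ is finite for one $t$, then it is finite for all $t$, and the densities $f_t$ satisfy
\begin{equation}\label{eq:chain}
\cH[f_{t_1}]-\cH[f_{t_0}]=\frac12\int_{t_0}^{t_1}\!\!\iint F_t\,\tn\log f_t\cdot U_t\,dv\,dv_*\,dt,\qquad0\le t_0\le t_1\le T .
\end{equation}
The inner integral is understood to be zero when $\cA_t=0$.
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
\leavevmode

\step{Strong upper gradient}
Let $\mu$ be absolutely continuous with $\int\sqrt D\,|\dot\mu|\,dt<\infty$. Then $\mu_t$ has a density for almost every $t$ with $|\dot\mu|(t)>0$. Proposition~\ref{prop:speed}(b) gives a field with $\cA_t=|\dot\mu|^2$. The required inequality follows from \eqref{eq:chain} and the Cauchy--Schwarz inequality.

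\step{(i) implies (ii) and (iii)}
Take $U=-\tn\log f$, so that $\cA_t=D(f_t)$ and \eqref{eq:hyp} holds. Then \eqref{eq:chain} is the identity \eqref{eq:identity}, which gives (ii). If the curve lies in $\sX$, Proposition~\ref{prop:speed}(a) gives $|\dot f|^2\le D(f_t)$, and \eqref{eq:EDI} follows. The entropy is continuous in time by \eqref{eq:identity}, so $f\in C([0,T];L^1)$ by \eqref{eq:strong}. The conservation laws follow from Lemmas~\ref{lem:moment} and~\ref{lem:conserve}.

\step{(iii) implies (ii)}
Since $\cH$ is bounded below, \eqref{eq:EDI} shows that $D(\mu_t)$ is integrable. Hence almost every $\mu_t$ has a density, and Proposition~\ref{prop:speed}(b) applies.

\step{(ii) implies (i)}
Both $\cA_t$ and $D(\mu_t)$ are integrable, so the chain rule applies and gives
\[
0\ge\cH[f_T]-\cH[f_0]+\frac12\int_0^T\big(\cA_t+D(f_t)\big)dt=\frac14\int_0^T\!\!\iint F\,\big|U+\tn\log f\big|^2\,dv\,dv_*\,dt .
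\]
Thus $U=-\tn\log f$ almost everywhere with respect to $F\,dv\,dv_*\,dt$.
\end{proof}

\subsection{Gaussian averages near the diagonal}

For $0<\eps\le1$, let $G^\eps$ be the centered Gaussian density with covariance $\eps\,\mathrm{Id}$, on $\R^d$ or $\R^{2d}$ according to context. Let $P_\eps$ be the convolution with $G^\eps$. For $\mu\in\sP_{2,E}$ we write
\[
f^\eps=P_\eps\mu,\qquad F^\eps=f^\eps f^\eps_*=P_\eps(\mu\otimes\mu),\qquad\phi^\eps=P_\eps\log f^\eps .
\]
Up to a constant, $\phi^\eps$ is the first variation of $\mu\mapsto\cH[P_\eps\mu]$.

\begin{lemma}[log-derivative estimates]\label{lem:log}
There is $C=C(\eps,E)$ such that, for $0\le s\le3$,
\[
|\log f^\eps|\le C\jap v^2,\qquad|\nabla\log f^\eps|\le C\jap v,\qquad\int\jap v^sf^\eps|\nabla\log f^\eps|^2\,dv\le Cm_s(\mu).
\]
\end{lemma}

\begin{proof}
Let $\pi_v$ be the probability measure $G^\eps(v-v')\mu(dv')/f^\eps(v)$. Then $\eps\nabla\log f^\eps(v)=\int(v'-v)\,d\pi_v(v')$. Three applications of Jensen's inequality give
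\[
\frac\eps2|\nabla\log f^\eps(v)|^2\le\int\frac{|v-v'|^2}{2\eps}\,d\pi_v(v')\le\log\frac{G^\eps(0)}{f^\eps(v)}\le\int\frac{|v-v'|^2}{2\eps}\,d\mu(v').
\]
This proves the pointwise bounds. For the last bound, multiply the first inequality by $\jap v^sf^\eps(v)$ and integrate.
\end{proof}

We now use the orthonormal coordinates
\[
Z=(x,y),\qquad x=\frac{v-v_*}{\sqrt2},\qquad y=\frac{v+v_*}{\sqrt2}.
\]
The exchange of $v$ and $v_*$ becomes $x\mapsto-x$, and $L=2x\wedge\nabla_x$ generates the rotations in $x$. These rotations commute with $P_\eps$. Hence $LP_\eps\Phi=P_\eps L\Phi$ whenever $\Phi$ and $\nabla\Phi$ are continuous and grow polynomially.

Call a continuous field $g(x,y)$ of polynomial growth \emph{balanced} if it is even in $x$ and has zero mean on every sphere $\{|x|=r\}\times\{y\}$. If $\phi\in C^1(\R^d)$ has a gradient of polynomial growth, then $L\phi$ is balanced, since $\phi+\phi_*$ is even in $x$. Define the symmetric kernels
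\begin{align*}
k_\eps(Z,Z')&=(2\pi\eps)^{-d/2}\,G^\eps(y-y')\,e^{-\frac{|x|^2+|x'|^2}{2\eps}}\cosh\frac{x\cdot x'}\eps,\\
\kappa_\eps(Z,Z')&=(2\pi\eps)^{-d/2}\,G^\eps(y-y')\,e^{-\frac{|x|^2+|x'|^2}{2\eps}}\Big(\cosh\frac{x\cdot x'}\eps-1\Big).
\end{align*}
The first is the even part in $x'$ of $G^\eps(Z-Z')$, so it represents $P_\eps$ on functions that are even in $x$. The difference $k_\eps-\kappa_\eps$ is radial in $x'$. Therefore
\begin{equation}\label{eq:balanced}
P_\eps g(Z)=\int\kappa_\eps(Z,Z')\,g(Z')\,dZ'\qquad\text{if $g$ is balanced}.
\end{equation}

\begin{lemma}[Kernel estimate]\label{lem:kernel}
For $|\alpha|\le4$ and $x\ne0$, with $C$ independent of $\eps$,
\[
\int\frac{\kappa_\eps^2}{k_\eps}(Z,Z')\,(\eps+|x'|^2)^{\alpha/2}\,dZ'\le C|x|^\alpha .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\eps=1$. If $|x|\ge1$, we use $0\le\kappa_1\le k_1$ and Peetre's inequality $\jap{x'}^\alpha\le4\jap x^\alpha\jap{x-x'}^4$. The integral is at most $C\jap x^\alpha\le C|x|^\alpha$.

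If $|x|\le1$, we use $\cosh t-1\le\frac{t^2}2\cosh t$, which gives $\kappa_1^2/k_1\le\frac14|x|^4|x'|^4k_1$. The integral is at most $C|x|^4\le C|x|^\alpha$.
\end{proof}

The next lemma is the central estimate. It uses Lemma~\ref{lem:kernel} twice, with $\alpha=-\gamma$ and with $\alpha=\gamma$. We set $w_\eps=(\eps+|x|^2)^{\gamma/2}$.

\begin{lemma}\label{lem:key}
Let $f\in\sP_{2,E}$ be a density. The following hold with $C$ depending only on $d$ and $\gamma$.
\begin{enumerate}[label=(\alph*)]
\item For every balanced $g$,
\[
\iint|z|^\gamma F\,|P_\eps g|^2\le C\iint w_\eps F^\eps|g|^2 .
\]
\item The field $g^\eps=L\log f^\eps=LF^\eps/F^\eps$ satisfies
\[
\iint w_\eps F^\eps|g^\eps|^2\le CD(f).
\]
\item If $D(f)<\infty$, then $\iint F|\tn\phi^\eps|^2\le CD(f)$, and $\tn\phi^\eps\rightharpoonup\tn\log f$ weakly in $L^2(F)$ as $\eps\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\leavevmode

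\step{Proof of (a)}
By \eqref{eq:balanced}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:kernel} with $\alpha=-\gamma$,
\[
|P_\eps g(Z)|^2\le\Big(\int\frac{\kappa_\eps^2}{k_\eps}\,w_\eps^{-1}\,dZ'\Big)\Big(\int k_\eps\,w_\eps|g|^2\,dZ'\Big)\le C|x|^{-\gamma}\,P_\eps\big(w_\eps|g|^2\big)(Z).
\]
Multiply by $|z|^\gamma F$, integrate, and move $P_\eps$ onto $F$.

\step{Proof of (b)}
We may assume $D(f)<\infty$, so that $LF=F\xi$ on $\Omega$. Since $F$ is even in $x$, we have $F^\eps(Z')=\int k_\eps(Z,Z')F(Z)\,dZ$. The kernel $\kappa_\eps$ is invariant under simultaneous rotations of $x$ and $x'$, so $L_{Z'}k_\eps=L_{Z'}\kappa_\eps=-L_Z\kappa_\eps$. Hence
\begin{equation}\label{eq:LFeps}
LF^\eps(Z')=-\int F(Z)\,L_Z\kappa_\eps(Z,Z')\,dZ=\int\kappa_\eps(Z,Z')\,F(Z)\,\xi(Z)\,dZ .
\end{equation}
To justify the second equality, multiply $\kappa_\eps(\cdot,Z')$ by cutoffs in $C_c^\infty(\Omega)$ that depend only on $|x|$ and $y$ and increase to $1$. They are annihilated by $L$. They can be removed by dominated convergence, because $L_Z\kappa_\eps$ and $|x|^{-\gamma}\kappa_\eps^2$ are bounded for fixed $Z'$.

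From \eqref{eq:LFeps} and the Cauchy--Schwarz inequality,
\[
\frac{|LF^\eps(Z')|^2}{F^\eps(Z')}\le\int\frac{\kappa_\eps^2}{k_\eps}(Z,Z')\,F(Z)\,|\xi(Z)|^2\,dZ .
\]
Integrate against $w_\eps(Z')$ and apply Lemma~\ref{lem:kernel} with $\alpha=\gamma$.

\step{Proof of (c)}
By Lemma~\ref{lem:log}, $g^\eps$ is balanced and $L\phi^\eps=P_\eps g^\eps$. The bound follows from (a), (b) and \eqref{eq:iso}.

In view of this bound, the weak convergence follows once we show that $\iint F\eta\cdot P_\eps g^\eps\to\iint F\eta\cdot\xi$ for every $\eta\in C_c^\infty(\Omega)$. We write
\[
\iint F\eta\cdot P_\eps g^\eps=\iint\eta\cdot LF^\eps+R_\eps,
\]
where
\[
R_\eps=\int\!\!\int G^\eps(Z-Z')\,F(Z)\,\big(\eta(Z)-\eta(Z')\big)\cdot g^\eps(Z')\,dZ\,dZ' .
\]
The first term equals $-\iint F^\eps L\cdot\eta$, which tends to $-\iint F\,L\cdot\eta=\iint F\xi\cdot\eta$. By (b) and the Cauchy--Schwarz inequality,
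\[
R_\eps^2\le CD(f)\,\sup_Z\int G^\eps(Z-Z')\,\frac{|\eta(Z)-\eta(Z')|^2}{w_\eps(Z')}\,dZ' .
\]
The integrand vanishes unless $Z$ or $Z'$ lies in the support of $\eta$. In that case $1/w_\eps(Z')\le\eps^{-1/2}+C_\eta\jap{Z-Z'}^4$. Since $\eta$ is Lipschitz, the supremum is $O(\eps^{1/2})$.
\end{proof}

\subsection{Proof of the chain rule}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $E=\sup_tm_2(\mu_t)$. By \eqref{eq:hyp} and Lemma~\ref{lem:moment}, for almost every $t$ either $\cA_t=0$ or $D(\mu_t)<\infty$, and
\begin{equation}\label{eq:dom}
\int_0^T\big(\cA_t\,m_{2+\gamma_+}(\mu_t)\big)^{1/2}dt<\infty .
\end{equation}
Times with $\cA_t=0$ contribute nothing below. At almost all other times $\mu_t$ has a density $f_t$.

\step{Regularized and truncated entropy}
Fix $\eps,\delta\in(0,1]$. By Lemma~\ref{lem:conserve}, we may use $G^\eps(u-\cdot)$ as a test function for each $u\in\R^d$. Thus $t\mapsto f^\eps_t(u)$ is absolutely continuous, with
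\[
\partial_tf_t^\eps(u)=\frac12\iint F_t\,\tn[G^\eps(u-\cdot)]\cdot U_t\,dv\,dv_* .
\]
Moreover,
\[
\int\big|\tn[G^\eps(u-\cdot)]\big|\,du\le|z|^{1+\frac\gamma2}\min\big(2\|\nabla G^\eps\|_1,\,|z|\,\|\nabla^2G^\eps\|_1\big)\le C_\eps\jap z^{1+\frac\gamma2}.
\]
Let $\beta_\delta(r)=\int_0^r\log(r'+\delta)\,dr'$. Its derivative is bounded on the range of $f^\eps$. By \eqref{eq:dom}, Fubini's theorem applies and gives
\begin{equation}\label{eq:epsdelta}
\int\beta_\delta(f^\eps_{t_1})-\int\beta_\delta(f^\eps_{t_0})=\frac12\int_{t_0}^{t_1}\!\!\iint F_t\,\tn\phi^{\eps,\delta}_t\cdot U_t\,dv\,dv_*\,dt,
\end{equation}
where $\phi_t^{\eps,\delta}=P_\eps\log(f_t^\eps+\delta)$.

\step{Convergence $\delta\to0$}
By monotone convergence, $\int\beta_\delta(f_t^\eps)\to\cH[f_t^\eps]-1$, which is finite. For the right-hand side, $L(\phi^{\eps,\delta}-\phi^\eps)=P_\eps g$, where $g=L\log(1+\delta/f^\eps)$ is balanced and
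\[
|g|\le|z|\Big(\frac\delta{f^\eps+\delta}|\nabla\log f^\eps|+\frac\delta{f_*^\eps+\delta}|\nabla_*\log f_*^\eps|\Big).
\]
Lemma~\ref{lem:key}(a) yields
\[
\iint F\,|\tn\phi^{\eps,\delta}-\tn\phi^\eps|^2\le C_\eps\iint\big(\jap v^{2+\gamma_+}+\jap{v_*}^{2+\gamma_+}\big)F^\eps\Big(\frac\delta{f^\eps+\delta}\Big)^2|\nabla\log f^\eps|^2 .
\]
By Lemma~\ref{lem:log}, this is at most $C_{\eps,E}\,m_{2+\gamma_+}(f_t)$, and it tends to zero with $\delta$ by dominated convergence. Using \eqref{eq:dom} for the time integral, we obtain from \eqref{eq:epsdelta}
\begin{equation}\label{eq:epschain}
\cH[f^\eps_{t_1}]-\cH[f^\eps_{t_0}]=\frac12\int_{t_0}^{t_1}\!\!\iint F_t\,\tn\phi_t^\eps\cdot U_t\,dv\,dv_*\,dt .
\end{equation}

\step{Convergence $\eps\to0$}
By Lemma~\ref{lem:key}(c), the inner integral in \eqref{eq:epschain} converges to the one in \eqref{eq:chain} for almost every $t$. It is bounded by $C\sqrt{\cA_tD(f_t)}$, which is integrable. So the right-hand side of \eqref{eq:epschain} converges to that of \eqref{eq:chain}, a finite quantity.

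On the left, $\cH[f_t^\eps]\le\cH[\mu_t]$ by Jensen's inequality. Together with lower semicontinuity, this gives $\cH[f^\eps_t]\to\cH[\mu_t]\in(-\infty,+\infty]$ for every $t$. If one of these limits is finite, all of them are, and \eqref{eq:chain} follows.
\end{proof}

\section{JKO scheme for the Landau equation}\label{sec:JKO}

In this section $\gamma\in(-4,0)$. To apply the abstract theory we compare the slope of $\cH$ with $\sqrt D$. As in \cite[Section 5]{CDDW}, we do so by moving a density along a smooth auxiliary flow.

\begin{lemma}\label{lem:slope}
If $f\in\sX$ and $\cH[f]<\infty$, then $\sqrt{D(f)}\le|\partial^-\cH|(f)$.
\end{lemma}

\begin{proof}
Since $D$ is weakly lower semicontinuous on densities, it suffices to prove the bound for the local slope. In \eqref{eq:dual} we may restrict to fields $\eta$ that are invariant under $v\leftrightarrow v_*$, because the functional is concave and invariant under this exchange. Fix such an $\eta$, and define $B\in C_c^\infty(\Omega;\R^d)$ by
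\[
B\cdot u=\eta\cdot(z\wedge u)\qquad\text{for all }u\in\R^d .
\]
Then $B\perp z$, $|B|\le|z||\eta|$, $B(v_*,v)=-B(v,v_*)$, and $(\nabla-\nabla_*)\cdot B=L\cdot\eta$.

The Vlasov equation with smooth compactly supported kernel
\[
\partial_t\mu+\nabla\cdot(\mu V[\mu])=0,\qquad V[\mu](v)=\int B(v,v_*)\,d\mu(v_*),\qquad\mu_0=f,
\]
has a solution transported by a flow of diffeomorphisms \cite{Dob}. By symmetrization, $(\mu,U)\in\GCE_1$ with $U=|z|^{-1-\gamma/2}B$. The energy is conserved by Lemma~\ref{lem:conserve}, so $\mu_t\in\sX$. Therefore
\[
d_L(f,\mu_t)\le t\,(N+o(1))\quad\text{as }t\to0,\qquad N^2=\frac12\iint F|z|^{-\gamma}|\eta|^2 .
\]
The change of variables along the flow gives
\[
\cH[f]-\cH[\mu_t]=\int_0^t\!\!\int\nabla\cdot V[\mu_r]\,d\mu_r\,dr=\frac t2\iint F\,L\cdot\eta+o(t).
\]
Hence $\frac12\iint F\,L\cdot\eta\le N\,|\partial\cH|(f)$ whenever the slope is finite. The expression in \eqref{eq:dual} is then at most $4N|\partial\cH|(f)-2N^2\le2|\partial\cH|^2(f)$.
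\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:JKO}]
We work in $\{\nu\in\sX:d_L(\mu_0,\nu)<\infty\}$, with the weak topology as auxiliary topology. By Proposition~\ref{prop:lsc}, this space is complete, $d_L$ is weakly lower semicontinuous, and closed balls are weakly compact. The entropy is weakly lower semicontinuous and bounded below. These are the assumptions of \cite[Section 2.1]{AGS}.

Under these assumptions, \cite[Corollary 2.2.2, Proposition 2.2.3 and Section 3.4]{AGS} show that the minimizers exist and that, along a subsequence, $\mu_t^\tau\rightharpoonup\mu_t$ for every $t$. The limit is absolutely continuous on bounded intervals and satisfies
\[
\limsup_{\tau\to0}\cH[\mu^\tau_t]+\frac12\int_0^t|\dot\mu|^2\,dr+\frac12\int_0^t|\partial^-\cH|^2(\mu_r)\,dr\le\cH[\mu_0].
\]
By Lemma~\ref{lem:slope}, we may replace $|\partial^-\cH|^2$ by $D$. Lower semicontinuity of $\cH$ and Proposition~\ref{prop:speed}(b) then give condition (ii) of Theorem~\ref{thm:equiv} on every $[0,T]$. So $\mu$ is an H-solution and a curve of maximal slope.

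Finally, since $\sqrt D$ is a strong upper gradient,
\[
\cH[\mu_0]\le\cH[\mu_t]+\frac12\int_0^t\big(|\dot\mu|^2+D(\mu_r)\big)\,dr .
\]
Comparing the two inequalities gives $\cH[\mu_t^\tau]\to\cH[\mu_t]$. The convergence is strong in $L^1$ by \eqref{eq:strong}.
\end{proof}

\section{Regularity of H-solutions in the Coulomb case}\label{sec:coulomb}

We now fix $d=3$ and $\gamma=-3$, and prove Theorem~\ref{thm:coulomb}. The point is to show that an arbitrary H-solution propagates a weighted $L^2$ bound for a short time. For smooth solutions such estimates are known, see for instance \cite{GL}, but an H-solution cannot be used as its own test function. We apply the chain rule to $f+h$ for a large background $h$. This produces a functional that is quadratic where $f\ll h$ and entropic where $f\gg h$. The use of such modified entropies is inspired by \cite{GGIV}.

\subsection{Preparatory results}

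We use the notation $\|g\|_{L^2_5}=\|\jap v^5g\|_2$ and
\[
a(z)=\frac{\Pi[z]}{|z|},\qquad b=\nabla\cdot a=-\frac{2z}{|z|^3},\qquad A[g]=a*g,\qquad b[g]=b*g .
\]
Recall that $\nabla\cdot b[g]=-8\pi g$. We rely on the following known results.

\begin{enumerate}[label=(\textbf{R\arabic*})]
\item\label{R1} If $f$ is a probability density with $m_5(f)$, $\cH[f]$ and $D(f)$ finite, then $\sqrt f\in H^1_{\rm loc}$ and
\[
\mathcal I(f):=\int\jap v^{-3}\,\frac{|\nabla f|^2+|v\times\nabla f|^2}f\,dv\le C(1+D(f)),
\]
where $C$ depends on upper bounds for $m_5(f)$ and $\cH[f]$. This is due to Desvillettes \cite{D15,D20}; see \cite[Section 6.2]{CDDW} for this form.

\item\label{R2} An energy-conserving H-solution is a weak solution in the usual sense. If $m_s(f_0)<\infty$, then $\sup_{[0,T]}m_s(f_t)<\infty$ \cite{D15}.

\item\label{R3} If $g\ge0$ and $g\ge\lambda$ on a subset of $B_R$ of measure at least $\lambda>0$, then $A[g]\ge c(\lambda,R)\jap v^{-3}\mathrm{Id}$. A probability density has this property with $\lambda$ and $R$ depending only on upper bounds for its energy and entropy \cite[Lemmas 3.2 and 3.3]{Sil}.

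\item\label{R4} If $g_0\in L^2_5$ and $m_{92}(g_0)<\infty$, there is at most one weak solution starting from $g_0$ in $L^\infty(0,T;L^2)$. This is the theorem of Chern and Gualdani \cite{CG} with $p=2$.

\item\label{R5} If $m_5(g_0)$ and $\cH[g_0]$ are finite, there is a global H-solution starting from $g_0$ which is smooth for $t>0$ and satisfies $\int|\nabla g_t|^2/g_t\le C(1+1/t)$ on $(0,T]$. The constant depends on $T$ and on upper bounds for $m_5(g_0)$ and $\cH[g_0]$. This is the solution of Ji \cite{Ji}; the bounds on the dissipation and on the Fisher information pass from the classical approximating solutions to the limit by lower semicontinuity.
\end{enumerate}

We also need three elementary bounds. For $g\ge0$ and $e\in\R^3$,
\begin{align}
\big\||\cdot|^{-1}*g\big\|_\infty&\le C\big(\|g\|_1+\|g\|_2\big),\label{eq:pot}\\
A[g](v)\,e\cdot e&\le C\big(m_5(g)+\|g\|_{L^2_5}\big)\jap v^{-3}\big(|e|^2+|v\times e|^2\big),\label{eq:Aup}\\
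\|g\|_{L^2_5}^2&\le\|\jap v^{-3}g\|_3^{3/2}\,m_{29}(g)^{1/2}.\label{eq:interp}
\end{align}
The first and the third follow from H\"older's inequality. For the second, write $a(z)e\cdot e=|z|^{-3}|z\times e|^2$. Where $|z|\ge1$, use $|z|^{-3}\le C\jap v^{-3}\jap{v_*}^3$ and $|z\times e|\le|v\times e|+|v_*||e|$. Where $|z|\le1$, use $\jap v\le C\jap{v_*}$ and the Cauchy--Schwarz inequality.

Let $f$ be an H-solution with $m_{92}(f_0)<\infty$. Its entropy and its moment of order $92$ are bounded on $[0,T]$, by Theorem~\ref{thm:equiv} and \ref{R2}. The Sobolev inequality gives $\|\jap v^{-3}f\|_3\le C(1+\mathcal I(f))$. With \ref{R1} and \eqref{eq:interp}, we find
\begin{equation}\label{eq:L2ae}
\|f_t\|_{L^2_5}\le C(1+D(f_t))^{3/4}\in L^1(0,T).
\end{equation}

\subsection{Short-time propagation of the $L^2$ norm}

\begin{proposition}\label{prop:L2}
Let $f$ be an H-solution with $m_{92}(f_0)<\infty$, and suppose that $f_{t_0}\in L^2_5$ for some $t_0\in[0,T)$. Then $\|f_t\|_{L^2_5}$ is bounded on $[t_0,t_0+\sigma]$ for some $\sigma>0$.
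\end{proposition}

\begin{proof}
For $K\ge1$, let $h=K\jap v^{-10}$ and $\ell=\nabla\log h$. The field $\ell$ is bounded, Lipschitz, and independent of $K$. Define
\[
Y_K(t)=K\int\Big[(f_t+h)\log\Big(1+\frac{f_t}h\Big)-f_t\Big]dv=\int\jap v^{10}\int_0^{f_t}h\log\Big(1+\frac rh\Big)\,dr\,dv .
\]
As $K\uparrow\infty$, $Y_K(t)$ increases to $\frac12\|f_t\|_{L^2_5}^2$. We shall prove that $Y_K$ is absolutely continuous and that
\begin{equation}\label{eq:ode}
Y_K'\le C(1+\|f_t\|_2)\,Y_K+C\,Y_K^3,
\end{equation}
with $C$ independent of $K$. By \eqref{eq:L2ae} the coefficient is integrable in time. Hence $Y_K$ is bounded uniformly in $K$ on an interval $[t_0,t_0+\sigma]$, and the proposition follows.

\step{Step 1: Chain rule for $f+h$}
Let $M=1+\|h\|_1$ and $\tilde F=(f+h)(f_*+h_*)$. The probability densities $\bar f=(f+h)/M$ have bounded energy and finite initial entropy. They satisfy \eqref{eq:GCE} with the field $-M(F/\tilde F)\tn\log f$, whose action is at most $D(f_t)$.

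To bound $D(\bar f)$, write $\tilde F=F+fh_*+hf_*+hh_*$ and use the subadditivity of $\Phi\mapsto|L\Phi|^2/\Phi$. The last term contributes a finite constant. Each mixed term contributes at most
\[
2\int\frac{A[h]\nabla f\cdot\nabla f}f+C\iint\frac{fh_*}{|z|}\le C_K(1+D(f)),
\]
by \eqref{eq:Aup}, \ref{R1} and \eqref{eq:pot}. So $D(\bar f_t)$ is integrable in time, and Proposition~\ref{prop:chain} applies to $\bar f$.

Now $Y_K=K\int(f+h)\log(f+h)-K\int f\log h+\text{const}$, and $\log h$ is an admissible test function by Lemma~\ref{lem:conserve}. Therefore $Y_K$ is absolutely continuous, and for almost every $t$,
\begin{equation}\label{eq:Yprime}
Y_K'=-\frac12\iint F\,\tn\log f\cdot\tn\psi,\qquad\psi=K\log\Big(1+\frac fh\Big).
\end{equation}

\step{Step 2: Integration by parts at a fixed time}
Fix a time at which $D(f)<\infty$. Define
\[
\zeta=\nabla f-f\ell,\qquad S=\sqrt{1+f/h}-1,\qquad p=hS^2,\qquad\Gamma=f-h\log(1+f/h).
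\]
Then $0\le p,\Gamma\le f$, and
\begin{equation}\label{eq:grads}
\nabla\psi=\frac{K\zeta}{f+h},\qquad\nabla\Gamma-\Gamma\ell=\frac{f\zeta}{f+h},\qquad\nabla p-p\ell=\frac{\sqrt p\,\zeta}{\sqrt{f+h}} .
\end{equation}
We have $\jap v^{-3/2}\nabla\sqrt f\in L^2$ by \ref{R1}, and $\jap v^{3/2}\sqrt f\in L^2\cap L^4$ by \eqref{eq:L2ae}. Hence $\nabla f\in L^1\cap L^{4/3}$, and $f$, $p$, $\Gamma$ all belong to $W^{1,1}\cap W^{1,6/5}$. For $g$ in this space, $A[g]\in L^\infty$ and $b[g]=a*\nabla g\in L^6$, by the Sobolev and Hardy--Littlewood--Sobolev inequalities. The integrations by parts below are thus justified by density. Moreover, $\int A[f]\nabla f\cdot\nabla f/f<\infty$ by \eqref{eq:Aup}, so we may expand the product in \eqref{eq:Yprime}.

Using the symmetry between $v$ and $v_*$, and then \eqref{eq:grads}, we get
\begin{align*}
Y_K'&=-\int A[f]\nabla f\cdot\nabla\psi+\int f\nabla\psi\cdot b[f]\\
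&=-K\int\frac{A[f]\zeta\cdot\zeta}{f+h}+K\int(\nabla\Gamma-\Gamma\ell)\cdot\big(b[f]-A[f]\ell\big).
\end{align*}
After integrating by parts, the terms containing $b[f]\cdot\ell$ cancel and we are left with
\begin{equation}\label{eq:Yid}
Y_K'=-K\int\frac{A[f]\zeta\cdot\zeta}{f+h}+8\pi K\int\Gamma f+K\int\Gamma\,A[f]:\frac{\nabla^2h}h .
\end{equation}

\step{Step 3: Cancelling the reaction term}
For large $f$, the second term in \eqref{eq:Yid} is of order $Kf^2$. We compensate it with the part $A[p]$ of the diffusion. Since $a\ge0$, the last identity in \eqref{eq:grads} and Young's inequality give
\begin{align*}
\int\frac{A[p]\zeta\cdot\zeta}{f+h}&\ge\iint(\nabla p-p\ell)\cdot a(z)\,(\nabla p-p\ell)_*\\
&=8\pi\int p^2+\iint pp_*\Big(\ell\cdot a(z)\ell_*-b(z)\cdot(\ell-\ell_*)\Big)\ \ge\ 8\pi\int p^2-C\iint\frac{pp_*}{|z|}.
\end{align*}
Next, $f-p=2hS$ and $\Gamma-p=2h(S-\log(1+S))$. It follows that
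\[
p\le\Gamma\le2p,\qquad\Gamma f-p^2=p(\Gamma-p)+(f-p)\Gamma\le3p(f-p)=6h^2S^3 .
\]
Also $K\int\Gamma\le Y_K$, because $\frac r{r+h}\le\log(1+\frac rh)$. Set $q=\sqrt{Kp}$, so that $\|q\|_2^2\le Y_K$ and $Kh^2S^3=\jap v^{-5}q^3$. Inserting these bounds and \eqref{eq:pot} in \eqref{eq:Yid}, we obtain
\begin{equation}\label{eq:almost}
Y_K'\le-K\int\frac{A[f-p]\zeta\cdot\zeta}{f+h}+48\pi\int\jap v^{-5}q^3+C(1+\|f\|_2)\,Y_K .
\end{equation}

\step{Step 4: Conclusion}
We have $f-p=2hS\ge\frac45\min(f,h)\ge\frac45\min(f,\jap v^{-10})$. By \ref{R3}, $A[f-p]\ge c\jap v^{-3}\mathrm{Id}$, with $c$ independent of $K$ and $t$. Since $2\nabla q=\sqrt K\,\zeta/\sqrt{f+h}+q\ell$, the Sobolev inequality gives
\[
K\int\frac{A[f-p]\zeta\cdot\zeta}{f+h}\ge c\,\|\jap v^{-3/2}q\|_6^2-CY_K .
\]
By H\"older's inequality,
\[
\int\jap v^{-5}q^3\le\|\jap v^{-3/2}q\|_6^{3/2}\,\|q\|_2^{3/2}\le\|\jap v^{-3/2}q\|_6^{3/2}\,Y_K^{3/4}.
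\]
Young's inequality now turns \eqref{eq:almost} into \eqref{eq:ode}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coulomb}}

Let $f$ be an H-solution starting from $f_0$, and let $t_0\in[0,T)$ be such that $f_{t_0}\in L^2_5$. By \eqref{eq:L2ae}, almost every time qualifies. Let $g$ be the solution given by \ref{R5} with $g_{t_0}=f_{t_0}$. For $t>t_0$, its Fisher information is finite, so $g_t\in L^3$. By \ref{R2} and \eqref{eq:interp}, $g_t\in L^2_5$ for every $t\ge t_0$.

Let $t_1$ be the supremum of the times $t\le T$ such that $f=g$ on $[t_0,t]$. By continuity, $f_{t_1}=g_{t_1}\in L^2_5$. Suppose that $t_1<T$. Proposition~\ref{prop:L2} applies to both solutions and shows that they are bounded in $L^2$ on some interval $[t_1,t_1+\sigma]$. They coincide there by \ref{R2} and \ref{R4}, which contradicts the definition of $t_1$. Hence $f=g$ on $[t_0,T]$.

The constant in \ref{R5} is uniform in $t_0$. Letting $t_0\downarrow0$, we obtain the smoothness of $f$ on $(0,T]\times\R^3$ and the bound on its Fisher information.

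If $f_0\in L^2_5$, we may take $t_0=0$, and every H-solution equals the same $g$. By Theorem~\ref{thm:JKO}, all limit points of the scheme are then equal to $g$, so the whole family converges. \qed

\end{document}
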